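# Smooth tropicalizations of abelian varieties and Drinfeld quotients, and a tropical Kodaira embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an abelian variety over a non-archimedean field has a smooth (locally matroidal) tropicalization if and only if it is totally degenerate. We also prove that every variety uniformized by Drinfeld's upper half space has one. This extends Jell's theorem on Mumford curves to all dimensions. Both results follow from a Kodaira embedding theorem for compact tropical manifolds and a lifting theorem.

## 1. Introduction

Let $K$ be an algebraically closed field of any characteristic, complete for a nontrivial non-archimedean absolute value. We tropicalize by $\log|\cdot|$ and put $\mathbb T=\mathbb R\cup\{-\infty\}$.

A tropical variety in $\mathbb R^N$ is *locally matroidal* if its multiplicities are $1$ and, in suitable integral affine coordinates near each point, it is an open piece of the Bergman fan of a matroid. Its closure in $\mathbb{TP}^N$ is *smooth* if, in addition, near each point with exactly $j$ coordinates equal to $-\infty$ it is the product of $\mathbb T^j$ and a locally matroidal set.

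Such tropicalizations retain a great deal of geometry. Cartwright [Car, Theorem 8] proved that all their initial degenerations are reduced linear spaces. Hence the variety is schön, and its Gröbner stratification is determined by the tropicalization. Itenberg, Katzarkov, Mikhalkin and Zharkov [IKMZ] showed that a smooth tropical limit determines the Hodge numbers of a complex family. These results raise the question of which varieties have a smooth tropicalization.

**Previous results.** Jell [Jel] answered this for curves: a smooth projective curve of positive genus has a smooth tropicalization in a toric variety exactly when it is a Mumford curve. In higher dimension the standard examples are linear spaces, toric varieties, products, and complete intersections constructed to fit a unimodular triangulation.

For a given variety of higher dimension, the strongest general results I know concern *faithful* tropicalization. They are due to Gubler, Rabinoff and Werner [GRW] and, for abelian varieties, to Kawaguchi and Yamaki [KY]. They embed a skeleton in the tropicalization, but do not control the rest of the tropicalization or its singularities.

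**New results.** All varieties and tropical manifolds in the following statements have dimension $n\ge1$.

**Theorem A.** *For an abelian variety $X$ over $K$, the following are equivalent.*

1. *$X$ is totally degenerate.*
2. *For every ample $\mathcal L$ and every sufficiently large $k$, there are sections of $\mathcal L^k$ that embed $X$ in some $\mathbb P^N$ with smooth tropicalization.*
3. *Some dense open subset of $X$ has a closed embedding in a torus with locally matroidal tropicalization.*

**Theorem B.** *Let $F\subset K$ be a local field and $\Omega^n$ Drinfeld's upper half space. Let $\Gamma\subset\mathrm{PGL}_{n+1}(F)$ be discrete, cocompact and torsion-free. For every sufficiently large $k$, there are $k$-canonical forms that embed $\Omega^n_K/\Gamma$ in some $\mathbb P^N$ with smooth tropicalization.*

This applies, for example, to Mumford's fake projective plane. Both theorems come from the next two, whose terms are defined in §2, §5 and §6.

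**Theorem C (tropical Kodaira embedding).** *Let $S$ be a compact tropical manifold without boundary and $L$ a positive line bundle on $S$. For every sufficiently large $k$ there are sections $f_0,\dots,f_N$ of $L^k$ such that the modification of $S$ along $f_0,\dots,f_N$ embeds in $\mathbb{TP}^N$ as a smooth tropical variety.*

**Theorem D.** *Let $X$ be a smooth projective variety with a matroidal fibration $X^{\rm an}\to S$. Let $\mathcal L$ be an ample line bundle that tropicalizes to a positive line bundle on $S$. For every sufficiently large $k$, there are sections of $\mathcal L^k$ that embed $X$ in some $\mathbb P^N$ with smooth tropicalization.*

There is also a consequence that does not mention tropical geometry.

**Corollary E.** *Every totally degenerate abelian variety over $K$ is a quotient of the Jacobian of a Mumford curve.*

We give no bounds on $k$ or $N$, and we do not claim that the hypothesis of Theorem D is necessary.

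**Method.** We need tropical sections whose corner loci meet each other, and the strata of $S$, with lattice index one. We lower indices by inserting box points, as in the Knudsen–Mumford–Waterman theorem [KKMS, HPPS]. Two difficulties arise.

- Dilation destroys the primitivity needed for an embedding. We therefore carry an undilated copy of each section along. This adapts ideas on mixed subdivisions from Adiprasito–Liu–Temkin [ALT] and Liu [Liu].
- A repair on one stratum may damage another. We prevent this by temporarily adding support functions of matroid polytopes to the monomials. At the end we remove them with a theorem of Backman and Liu [BL].

## 2. Systems of monomials

### Tropical manifolds

Let $\mathcal M$ be a loopless matroid on $E$. Put $V=\mathbb R^E/\mathbb R\mathbf 1$, and let $M\subset\mathbb Z^E$ be its lattice of integral linear functions. The vectors $e_i-e_j$ are *roots*. By total unimodularity, any set of roots spans a saturated sublattice.

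The Bergman fan $B(\mathcal M)\subset V$ consists of the $x$ whose maximum on each circuit is attained at least twice. Fix a basis $B_0$ and put
$$P=\operatorname{conv}\{e_{B_0}-e_B: B\text{ a basis}\},\qquad \theta(x)=\max_{u\in P}\langle u,x\rangle .$$
We use the following standard facts [AK, FS].

- The edges of $P$ are parallel to roots, and $B(\mathcal M)$ is a union of normal cones of $P$.
- Near $x$, the fan equals $x+B(\mathcal M_x)$, where $\mathcal M_x$ is the matroid of bases of minimal $x$-weight.
- The relatively open normal cone through $x$ spans the space $T_x$ of vectors that are constant on the components of $\mathcal M_x$.

The space $T_x$ is the largest linear space leaving $B(\mathcal M_x)$ invariant. Indeed, suppose $w_i\ne w_j$ with $i,j$ in a circuit $C$ of $\mathcal M_x$, and let $F$ be the flat spanned by $C\setminus\{i,j\}$. Then $-e_F$ lies in the fan, while $-e_F+\varepsilon w$ does not for small $\varepsilon\ne0$.

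A *tropical manifold* (without boundary) is a Hausdorff space $S$ with charts onto open subsets of $n$-dimensional Bergman fans and locally integral affine transition maps. "Affine" will mean integral slope and real constant term, unless we say "real affine".

By the preceding remark, $T_x$ is intrinsic. The closed sets $Z_d=\{x:\dim T_x\le d\}$ define the topological stratification of [Car]. Let $M_x$ be the lattice of integral linear functions on $T_x$. For $y$ near $x$ there is a surjective restriction map $M_y\to M_x$.

A *line bundle* $L$ is given by a cocycle of affine functions, and its sections are locally real-valued functions. It is *positive* if it has a section $\varphi$ which, in some chart around each point, is the restriction of a strictly convex function on a convex open subset of $V$.

Fix a compact $S$, a positive $L$, and such a $\varphi$. Triangulate $S$ compatibly with the $Z_d$, so finely that the closed star of each vertex $v$ lies in such a chart, on which $L$ is trivial. We take the chart to be linear on the simplices of the star. Let $P_v,\theta_v$ belong to this chart, and let $e$ bound the dimensions of the ambient spaces $V$.

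Write $U_\tau$ for the open star of a simplex $\tau$. It is conical about any interior point of $\tau$. So, in the chart of any vertex of $\tau$, each affine function on $U_\tau$ extends to $V$, and the strata of $U_\tau$ are its nonempty intersections with relatively open normal cones. A nonempty intersection of open stars is an open star.

Fix a metric on $S$ and $R>0$ such that each closed ball of radius $3R$ lies in some $U_v$. For each centre $x$ choose such a $v$, and a real affine function $\ell_x$ supporting $\varphi$ at $x$ in that chart. By strict convexity and compactness there is $\gamma>0$, independent of $x$, such that
$$\ell_x(y)<\varphi(y)-4\gamma\qquad\text{for } y\in\overline U_v \text{ with } \operatorname{dist}(x,y)\ge R/2. \tag{2.1}$$

### Systems

A *monomial* of degree $k$ with domain $U_a=U_\tau$ is a formal sum
$$a=a^\circ+\sum_{v\in\tau}w_v\theta_v .$$
Here $a^\circ$ is an affine section of $L^k$ on $U_\tau$, the index $v$ runs over vertices, and the *weights* $w_v$ are nonnegative integers. A monomial is continuous on $\overline U_a$ and affine on each stratum. In a local trivialization it therefore has a slope $da\in M_x$ at each $x\in U_a$. It is *pure* if all weights vanish, and *rich* if some weight is at least $(n+1)(e+1)$.

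Given finitely many monomials whose domains cover $S$, put $f(x)=\max\{a(x):x\in U_a\}$. A monomial attaining this maximum is *active* at $x$. A *system* of degree $k$ is such a finite indexed collection of monomials of degree $k$, satisfying:

- **(S0)** $a<f$ on $\partial U_a$.
- **(S1)** $|f-k\varphi|<k\gamma$.
- **(S2)** If $a$ is active at $x$, then $U_a$ contains the closed ball of radius $2R$ about $x$, and $a<k(\varphi-4\gamma)$ at all points of $\overline U_a$ at distance at least $R$ from $x$.

We denote the system by $f$. By (S0), $f$ is continuous. Conditions (S1) and (S2) are needed only in §6. All three persist under uniformly small changes of the monomials.

The *sum* $f+f'$ consists of all $a+a'$ with nonempty domain $U_a\cap U_{a'}$. It is a system, and $a+a'$ is active exactly where both summands are. A *perturbation* adds a small constant to each monomial.

A *family* is a finite list $\mathbf f=(f_1,\dots,f_r)$ of systems, of degrees $k_j$. Let $A_j$ be the set of monomials of $f_j$ and $A=\bigsqcup A_j$. Let $A_j(x)$ and $A(x)$ be the subsets active at $x$. The family is pure, or rich, if all its monomials are.

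By compactness, $S$ is covered by finitely many arbitrarily small compact conical neighbourhoods $N_x$ with the following property:

> **(2.2)** After any sufficiently small perturbation, only members of $A(x)$ are active on $N_x$.

The notation $N_x$ always refers to a member of such a cover. We take $N_x$ so small that the conclusion of (S2) holds for every $a\in A(x)$ at every point of $N_x$.

### The index

A family is *generic* if at each $x$, for chosen $a_j\in A_j(x)$, the vectors
$$d(a-a_j)\in M_x\qquad(a\in A_j(x)\setminus\{a_j\},\ 1\le j\le r)$$
are linearly independent. A dependence forces one of finitely many nontrivial linear relations among the constant terms. So almost every perturbation is generic. In a generic family, at most $n$ systems have more than one active monomial at any point.

The *index* $\iota(x)$ is the index of the span of these vectors in its saturation. It is the order of the group
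$$\operatorname{Box}(x)=\Big\{m\in(\mathbb R/\mathbb Z)^{A(x)}:\ \sum_{a\in A_j(x)}m_a=0\text{ for all }j,\ \ \sum m_a\,da\in M_x\Big\}.$$
A generic family is *unimodular* if $\iota\equiv1$. By (2.2), genericity and unimodularity persist under small perturbations.

### Separation

A set $J\subset\{1,\dots,r\}$ *witnesses* a pair $(x,y)$ if each $f_j$ with $j\in J$ has exactly one active monomial at $x$ and exactly one at $y$, and the following holds. Consider combinations $\sum_{j\in J}c_jf_j$ with $c_j\in\mathbb Z$ and $\sum c_jk_j=0$.

- If $x\ne y$, some such combination has different values at $x$ and $y$.
- If $x=y$, every germ of an affine function at $x$ equals, up to a constant, such a combination in which the weights of the active monomials cancel formally.

A witness for $(x,y)$ also witnesses all nearby pairs. Near the diagonal this holds because chart coordinates separate points. It continues to do so after small perturbations, and after replacing a function $\theta_v$ throughout by a uniformly close function.

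A family is *separating* if every pair has a witness. By compactness of $S\times S$, this property is stable under the same changes.

The combinatorial core of the paper is the following statement.

**Proposition 2.1.** *For every sufficiently large $k$ there is a pure, unimodular, separating family all of whose systems have degree $k$.*

Call a family *good* if it is rich, generic and separating, and its degrees have greatest common divisor $1$.

**Lemma 2.2.** *A good family exists.*

*Proof.* Choose finitely many $\ell_x$ whose maximum exceeds $\varphi-\gamma$. By (2.1) they satisfy (S0)–(S2) with $k=1$.

Given a pair $(x,y)$, perturb them so that exactly one is active at $x$ and exactly one at $y$. For large $k$, replace each $k\ell$ by an affine section at bounded distance, and add $(n+1)(e+1)\theta_v$. This gives a rich system $f$ of degree $k$. Let $a$ be its active monomial at $x$. For large $k$, adding a chart coordinate or the constant $1$ to $a$ gives another system, with the corresponding monomials active at $x$ and $y$. These systems together with $f$ witness $(x,y)$.

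Finitely many such collections witness all pairs. Include two systems of consecutive degrees and perturb generically. ∎

## 3. Sums of systems

Fix a generic family $\mathbf f$. Consider systems obtained from its members by taking sums, with repetition allowed, and perturbing. Each of their monomials has an *exponent vector* in $\mathbb Z^A$, recording its summands.

For a family $\mathbf g$ of such systems, let $\Lambda_y\subset\mathbb Z^A$ be spanned by the differences of exponent vectors of monomials that are active at $y$ in a common system. Call $\mathbf g$ *saturated* if it is generic and every $\Lambda_y$ is saturated in $\mathbb Z^A$. This property passes to subfamilies and to small perturbations.

**Lemma 3.1.** *Any finite list of sums of perturbations of the $f_j$ has arbitrarily small saturated perturbations.*

*Proof.* First treat all summands as separate systems and perturb them generically. The differences of exponent vectors are then roots, so this family is saturated.

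Now merge two systems $u,u'$ of a saturated family into $u+u'$, and make a much smaller generic perturbation. By (2.2), the monomials $a+a'$ active at $y$ have $a$ and $a'$ active at some nearby point $z$. By genericity, the pairs $(a,a')$ that occur form a forest in a bipartite graph. The incidence matrix of a bipartite graph is totally unimodular. Hence the new $\Lambda_y$ is saturated in the old $\Lambda_z$, and so in $\mathbb Z^A$. Repeat until all the required sums are formed. ∎

**Lemma 3.2.** *Let $\mathbf g$ be saturated and obtained with sufficiently small perturbations. For $y\in N_x$, taking exponent vectors defines an injection $\operatorname{Box}_{\mathbf g}(y)\to\operatorname{Box}_{\mathbf f}(x)$.*

*Proof.* Represent an element by a real vector $m'$ with sum zero on each system. Its image $m$ lies in $\Lambda_y\otimes\mathbb R$, is supported on $A(x)$, and has sum zero on each $A_j$. The slope $\sum m_a\,da$ is integral on $T_y$, hence on $T_x$. If $m$ is integral, then $m\in\Lambda_y$ by saturation. Then $m'$ is integral by linear independence. ∎

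In particular, $\mathbf g$ is unimodular if $\mathbf f$ is.

## 4. Lowering the index

**Proposition 4.1.** *There is a good unimodular family.*

Let $\mathbf f$ be good, with $\iota=1$ on $Z_{d-1}$. Suppose that the maximum $D$ of $\iota$ on $Z_d$ exceeds $1$. Note that $r\ge2$, because $\mathbf f$ is separating.

### Boxes

A *box* is a pair $(m,\sigma)$ with the following properties.

- The vector $m\in[0,1)^A$ is nonzero, and each $h_j=\sum_{a\in A_j}m_a$ is an integer. Write $F$ for its support and $U_F=\bigcap_{a\in F}U_a$.
- The set $\sigma$ is a $d$-dimensional stratum of $U_F$ on which $\sum m_a\,da$ is integral.
- The *cell* $C=\{x\in\sigma:F\subset A(x)\}$ is nonempty.

There are finitely many boxes. Each cell is compact, since a limit point in $Z_{d-1}$ would have a nontrivial box group. If $F$ meets $A_j$, then $1\le h_j\le n$ and $2\le|F\cap A_j|\le n+1$.

A *packet* is a set of boxes with pairwise disjoint cells. Let $q$ be the least number of packets whose cells cover $\{x\in Z_d:\iota(x)=D\}$, and choose such packets $\mathcal B_1,\dots,\mathcal B_q$.

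We will construct a good family $\mathbf g$ with index $1$ on $Z_{d-1}$ and index at most $D$ on $Z_d$, whose points of index $D$ in $Z_d$ are covered by $q-1$ packets. Proposition 4.1 then follows by induction on $q$, then $D$, then $d$.

**Lemma 4.2.** *For each box there is a pure monomial $\mu$ on $U_F$, of degree $\sum h_jk_j$, such that $\mu\le\sum m_aa$, with equality exactly on the closure of $\sigma$.*

*Proof.* Write $\sum m_aa$ as a real affine section plus $\sum c_v\theta_v$, with $c_v\ge0$. Some $m_a$ is at least $1/(n+1)$, so richness gives a vertex $w$ with $c_w>e$.

For $v\ne w$, replace $\theta_v$ by a linear minorant that agrees with it on $\sigma$. In the chart of $w$ we obtain a function $\ell+c_w\theta_w+\text{const}$, with $\ell$ real linear. Let $\Phi$ be the face of $P_w$ dual to $\sigma$. The affine span of $\ell+c_w\Phi$ consists of all linear forms with a given integral restriction to $\sigma$. It therefore contains a translate of the lattice parallel to $\Phi$.

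Since $\Phi$ is a lattice polytope and $c_w>\dim\Phi$, the relative interior of $\ell+c_w\Phi$ contains a translate of a lattice parallelepiped of full dimension. Hence it contains a lattice point $u$. Then $u\le\ell+c_w\theta_w$, with equality exactly on the normal cone of $\Phi$. Take $\mu=u+\text{const}$. ∎

Put $h=\sum h_jf_j$ and $\delta=h-\mu$. Then $\delta\ge0$ on $\overline U_F$, and its zero set is $C$.

### Construction

Choose the cover in (2.2) so that $N_x$ misses every cell of $\mathcal B_1$ that does not contain $x$. Put
$$b_j=\big((n+1)!\big)^j,\qquad g=\sum_j b_jf_j .$$

Order $A$ so that $A_1$ comes first, then $A_2$, and so on. The *pivot* $p$ of a box in $\mathcal B_1$ is the first element of $F$. Let $i$ be the index with $p\in A_i$, and put $\nu=b_i/h_i\in\mathbb Z$. For $0\le l\le\nu$, the expression $g-lh$ is a nonempty sum of systems. For $l=\nu$ it contains no copy of $f_i$. The symbols $F,\mu,h,\delta,p,i,\nu$ all depend on the box.

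**Step 1.** Choose numbers $t_a>0$ for $a\in A$. Let $f_j^*$ be $f_j$ with each monomial $a$ raised by $t_a$, and put $f_0^*=0$. For each box in $\mathcal B_1$, choose distinct positive *thresholds* $\varepsilon_{s,l}$, for $1\le s\le2n+3$ and $1\le l\le\nu$, decreasing in $l$.

Make these choices in the order of $A$: first $t_a$, then the thresholds of the boxes with pivot $a$, then the next $t$, and so on. Each choice, here and in Steps 2–4, is sufficiently small in terms of all earlier choices.

For $1\le s\le2n+3$ and $0\le j\le r$, let $g_{s,j}$ be the union of the following collections of monomials, called *branches*:
$$
\begin{array}{lll}
(0)& [\,g+f_j^*\,],\\[2pt]
(l)& l\mu+[\,g-lh+f_j^*\,]+\varepsilon_{s,1}+\dots+\varepsilon_{s,l}, & 1\le l\le\nu,\\[2pt]
(*)& \mu+[\,g-h+f_i\,]+m_pt_p+\varepsilon_{s,1}, & \text{only if } j=i.
\end{array}
$$
The branches $(l)$ and $(*)$ occur once for each box in $\mathcal B_1$, and are restricted to $U_F$. Each bracket is a sum of systems, called the *block* of the branch.

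Branch $(l)$ exceeds branch $(l-1)$ by $\varepsilon_{s,l}-\delta$. Branch $(*)$ exceeds branch $(0)$ by $\varepsilon_{s,1}-\delta^*$, where
$$\delta^*=\delta+f_i^*-f_i-m_pt_p .$$
We have $\delta^*\ge\delta-t_p$ everywhere, and $\delta^*\ge(1-m_p)t_p$ on $C$. So the new branches are maximal only in a small neighbourhood of $C$. The region where $(*)$ is maximal is disjoint from all regions where some $(l)$ with $l\ge1$ is maximal. The neighbourhoods for different boxes are disjoint, and each meets $N_x$ only if $x\in C$.

Each $g_{s,j}$ is a rich system. Conditions (S0) and (S1) follow from the preceding paragraph. For (S2), consider a new monomial that is active on $N_x$. By Lemma 4.2 it is bounded, up to a small constant, by a nonnegative combination of members of $A(x)$ of the same total degree. Its domain is the intersection of their domains. So it inherits (S2) from them.

**Step 2.** In $g_{s,j}$, replace every unstarred $f_u$ by a perturbation $f_u^s$ that depends only on $s$ and $u$. Choose these so that the family of all $f_u^s$ is generic.

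*The family $(g_{s,j})$ is now separating.* To see this, cover $S\times S$, before Step 1, by finitely many compact sets, each with a single witness $J$ that is valid for all small perturbations. Let $(x,y)$ lie in one of them, and let $j\in J$. Since $f_j$ has only one active monomial at $x$ and $y$, these points stay away from the cells whose pivot lies in $A_j$. So no branch $(*)$ of $g_{s,j}$ is maximal there.

Call $s$ *spoiled* at a point if some $f_u^s$ has two active monomials there, or if $g_{s,0}$ has two maximal branches there. Genericity allows at most $n$ values of $s$ of the first kind. Distinctness of the thresholds allows at most one of the second kind. So some $s$ is spoiled at neither $x$ nor $y$.

For this $s$, the systems $g_{s,0}$ and $g_{s,j}$ with $j\in J$ each have one active monomial at $x$ and one at $y$. The difference of these monomials is the active monomial of $f_j^*$. So these systems witness $(x,y)$. The remaining steps are small perturbations, and preserve separation.

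**Step 3.** Perturb the thresholds in each $g_{s,j}$ so that they are distinct for distinct $j$. The following open condition then holds.

> **(T)** At each point at most one system has more than one maximal branch. It then has exactly two: either $(l-1)$ and $(l)$, or $(0)$ and $(*)$.

**Step 4.** Apply Lemma 3.1 to the list of all blocks, with a separate block for each branch of each system. Then make a still smaller perturbation so that $\mathbf g=(g_{s,j})$ is generic. The blocks still form a saturated family.

The degrees of $g_{s,j}$ and $g_{s,0}$ differ by $k_j$. So $\mathbf g$ is good.

### The index drops near the first packet

**Lemma 4.3.** *If $x$ lies in the cell of a box in $\mathcal B_1$ and $y\in N_x\cap Z_d$, then $\iota_{\mathbf g}(y)<D$.*

*Proof.* Here $y\in\sigma$ and $M_y=M_x$. Let $\Lambda\subset\mathbb Z^{A(x)}$ be the lattice of vectors with sum zero on each $A_j(x)$. Taking slopes embeds $\Lambda$ in $M_x$, with index $\iota_{\mathbf f}(x)\le D$ in its saturation. Assign to $\mu$ the exponent vector $m$.

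By (T) and the saturation of the blocks, the lattice defining $\iota_{\mathbf g}(y)$ is $\Lambda'$ or $\Lambda'+\mathbb Z\xi$. Here $\Lambda'$ is a saturated sublattice of $\Lambda$, coming from the blocks of the maximal branches. The vector $\xi\in\Lambda\otimes\mathbb R$ is the difference of two active monomials from tied branches, signed so that $\mu$ has coefficient $1$.

For $I\subset A(x)$, let $\lambda_I$ be the sum of the coordinates in $I$. We claim that there is a set $I$ meeting $F$ in exactly one element $a$, such that
$$\lambda_I(\Lambda')=0,\qquad \lambda_I(\xi)\in\{m_a,\ m_a-1\}\ \text{ if $\xi$ occurs}. \tag{4.1}$$

The claim implies the lemma. If $\xi$ does not occur, define it as $m$ minus an integer vector supported on $F\setminus\{a\}$ with the same sums $h_j$. Then $\lambda_I(\xi)=m_a$. Put $\Lambda_I=\Lambda\cap\ker\lambda_I$, and choose $a'\in F\setminus\{a\}$ in the same system as $a$. Then $\Lambda=\Lambda_I\oplus\mathbb Z(e_a-e_{a'})$. So $\Lambda_I\oplus\mathbb Z\xi$ has index
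$$|\lambda_I(\xi)|\,\iota_{\mathbf f}(x)<D$$
in its saturation in $M_x$. Both $\Lambda'$ and $\Lambda'\oplus\mathbb Z\xi$ are direct summands of it, so their indices are no larger.

To prove the claim, set to zero the $t_a$ with $a$ after $p$ and the perturbations of Steps 2–4. These were all chosen after the thresholds of our box. By compactness, there is a point $z\in N_x\cap Z_d$ such that every branch maximal at $y$, and every summand of a block monomial active at $y$, is maximal or active at $z$ in this simplified configuration. In that configuration $p$ is the only raised member of $F$, and every raised monomial is raised by at least $t_p$. There are five cases at $z$.

1. *Some $a\in F\setminus\{p\}$ is inactive in $\mathbf f$.* It is then inactive in $\mathbf f^*$ too. Take $I=\{a\}$.

In the remaining cases, all of $F\setminus\{p\}$ is active in $\mathbf f$.

2. *The pivot is active in $f_i$.* Then $z\in C$ and $\delta(z)=0$. Only the branches $(\nu)$ are maximal, and they contain no unstarred $f_i$. Any $a\in(F\cap A_i)\setminus\{p\}$ is inactive in $f_i^*$. Take $I=\{a\}$.

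3. *The pivot is inactive in both $f_i$ and $f_i^*$.* Take $I=\{p\}$.

4. *The pivot is inactive in $f_i$ and active in $f_i^*$, and $f_i^*(z)=f_i(z)$.* Then $\delta(z)=m_pt_p$, so $\delta^*(z)=0$. In each $g_{s,i}$ only $(*)$ is maximal. So no maximal branch contains $f_i^*$. Take $I=\{p\}$.

5. *The pivot is inactive in $f_i$ and active in $f_i^*$, and $f_i^*(z)>f_i(z)$.* Let $I$ be the set of monomials active in $f_i^*$. They are all raised, so $I\cap F=\{p\}$. Each $b\in I$ is inactive in $f_i$, because $b(z)=p(z)+t_p-t_b\le p(z)<f_i(z)$.

In cases 1–4, $\lambda_I$ vanishes on every active monomial of the block of every maximal branch. In case 5 its value on such a monomial is the number of copies of $f_i^*$ in the block. That number is unchanged from $(l-1)$ to $(l)$, and drops by one from $(0)$ to $(*)$. This proves (4.1). ∎

### The other packets

Suppose that $y\in N_x$ and that $x$ lies in no cell of $\mathcal B_1$. Only the branches $(0)$ are active at $y$, so Lemma 3.2 gives an injection $\operatorname{Box}_{\mathbf g}(y)\to\operatorname{Box}_{\mathbf f}(x)$. With Lemma 4.3, this shows that $\mathbf g$ has index $1$ on $Z_{d-1}$ and index at most $D$ on $Z_d$.

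A box $(m',\sigma')$ of $\mathbf g$ supported on the branches $(0)$ has a *parent* $(m,\sigma)$. Here $m$ is the fractional part of the exponent vector of $m'$, and $\sigma$ is the stratum of $U_F$ containing $\sigma'$. By Lemma 3.2 the parent is a box of $\mathbf f$. If $y\in N_x$ lies in the cell of $(m',\sigma')$, then $x$ lies in the cell of the parent.

For $2\le u\le q$, let $\mathcal B'_u$ consist of the boxes with parent in $\mathcal B_u$. Suppose two of them have cells through a point $y\in N_x$. The cells of their parents both contain $x$, so the parents coincide. By the injectivity in Lemma 3.2, the two boxes coincide. Thus $\mathcal B_u'$ is a packet.

Finally, let $y\in N_x\cap Z_d$ have index $D$. By Lemma 4.3, $x$ lies in no cell of $\mathcal B_1$. The injection of box groups is then a bijection, and $x$ has index $D$. So $x$ lies in the cell of a box in some $\mathcal B_u$ with $u\ge2$. The preimage of that box gives a box in $\mathcal B'_u$ whose cell contains $y$.

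Hence $q-1$ packets suffice for $\mathbf g$. This proves Proposition 4.1. ∎

## 5. The tropical embedding theorem

We use the following result of Backman and Liu [BL]: *every lattice polytope whose edges are parallel to roots has a regular unimodular triangulation.*

**Lemma 5.1.** *There is a pure, unimodular, separating family whose degrees have greatest common divisor $1$.*

*Proof.* Start with Proposition 4.1. We remove one $\theta=\theta_v$ at a time. Write $P=P_v$, and let $V$ and $M$ belong to the chart of $v$.

Take $2n+1$ copies of the whole family, indexed by $s$, and perturb them as in Lemma 3.1. Each copy is separating, and their union is unimodular.

Choose small generic vectors $\tau_s\in V$. For each monomial $a$ of copy $s$ with $\theta$-weight $w>0$, choose a generic $\tau_a$ much closer to $\tau_s$. Also choose heights $\omega_a$ that induce a regular unimodular triangulation of $wP$. For a still smaller $\eta>0$, replace $a$ by the monomials
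$$(a-w\theta)+\langle u,\ \cdot-\tau_a\rangle-\eta\,\omega_a(u),\qquad u\in wP\cap M .$$
Their maximum is uniformly close to $a$, so we again have systems.

*Separation.* It suffices to treat $\tau_a=\tau_s$ and $\eta=0$, since the rest is a small perturbation. In copy $s$ we have then replaced $\theta$ by $\theta(\cdot-\tau_s)$. At any point of $U_v$, genericity implies that this function is attained at a single vertex of $P$ for all but at most $n$ values of $s$. Given $(x,y)$, choose $s$ that is exceptional at neither point. A witness in copy $s$ is then still a witness.

*Unimodularity.* Let $y\in N_x$. If no member of $A(x)$ involves $\theta$, there is nothing to prove. Otherwise $N_x\subset U_v$.

For $z\in N_x$, put $R_z=\ker(M\to M_z)$, which is spanned by roots. Let $R_{a,z}\subset R_x$ be the lattice parallel to the face of $P$ maximizing $z-\tau_a$. It is also spanned by roots. Generic translates of cones meet transversally, so the sum $R_z+\sum_aR_{a,z}$ is direct. Being spanned by roots, it is saturated in $M$.

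For small $\eta$, compactness gives a point $z\in N_x$ near $y$ with $R_y\subset R_z$ and the following property. For each $a$, the $u$ active at $y$ are vertices of a unimodular simplex whose edge vectors lie in $R_{a,z}$. Hence the differences among monomials replacing a common $a$, taken over all $a$, give part of a basis of $\ker(M_y\to M_x)$.

Now pick one active representative for each $a$ that has one. The differences between representatives in a common system restrict to the old differences in $M_x$, and those are part of a basis of $M_x$. The two collections together are therefore part of a basis of $M_y$. ∎

**Proof of Proposition 2.1.** Take $2n+1$ copies $(f^s_j)$ of the family in Lemma 5.1, perturbed so that their union is generic. Fix a basis of the lattice $\{c\in\mathbb Z^r:\sum c_jk_j=0\}$.

Since $\gcd(k_j)=1$, for every large $k$ there is a vector $c^0$ with $\sum c_j^0k_j=k$ and all entries large. Let $\mathcal C\subset\mathbb Z_{>0}^r$ consist of $c^0$ and its translates by the basis vectors.

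The sums $\sum_jc_jf_j^s$, for all $s$ and all $c\in\mathcal C$, have degree $k$. They form a separating family. Indeed, for each pair $(x,y)$ some copy $s$ has no ties at either point, and the differences of its sums generate all its combinations of degree zero. Lemmas 3.1 and 3.2 give a small unimodular perturbation of this family. ∎

**Proof of Theorem C.** Let $f_0,\dots,f_N$ be as in Proposition 2.1. The *modification* along these sections is the compact space
$$\widehat S=\{(x,z_0,\dots,z_N):\ -\infty\le z_j\le f_j(x),\ \text{ and } z_j=f_j(x)\text{ if }|A_j(x)|=1\}.$$
Here $z_j$ lies in the fibre of $L^k$ at $x$. Map $\widehat S$ to $\mathbb{TP}^N$ by $(z_0:\dots:z_N)$. For $j$ in a witness of $(x,y)$, we have $z_j=f_j$ over both $x$ and $y$. It follows that the map is well defined and injective. It is therefore a homeomorphism onto its image.

Fix $x$, and write the active monomials of $f_j$ as $a_j,\ a_j+y_{j1},\dots,a_j+y_{je_j}$. By unimodularity, the $y_{jl}$ are part of a system of integral coordinates on $T_x$. So near $x$ we can write
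$$S=\mathbb R^{e_0}\times\dots\times\mathbb R^{e_N}\times B',$$
where $B'$ is a product of Bergman fans.

Over this neighbourhood, $\widehat S=H_0\times\dots\times H_N\times B'$. Here $H_j\subset\mathbb R^{e_j}\times\mathbb T$ is the standard tropical hyperplane on which
$$\max(0,\ y_{j1},\dots,y_{je_j},\ z_j-a_j)$$
is attained at least twice. Near $z_j=-\infty$, it is the product of $\mathbb T$ and a standard hyperplane in $\mathbb R^{e_j}$. A product of Bergman fans is the Bergman fan of a parallel connection. So $\widehat S$ has the required local form.

Finally, let $J$ witness $(x,x)$ and fix $j_0\in J$. The chart coordinates near $x$ are integral affine functions of the differences $z_j-z_{j_0}$ with $j\in J$. Each $z_j-a_j$ is $z_j-z_{j_0}$ plus such a function. So the map to $\mathbb{TP}^N$ has integral affine local inverses, and its image is smooth. ∎

## 6. Lifting

A *matroidal fibration* is a continuous map $\rho:X^{\rm an}\to S$ to a compact tropical manifold, with the following local form. The space $S$ is covered by open sets $W$, each isomorphic as a tropical manifold to an open subset of $\operatorname{Trop}(Y)$, where $Y$ is the intersection of a projective linear space with the coordinate torus. Moreover, $\rho^{-1}(W)\to W$ is isomorphic to $\operatorname{trop}^{-1}(W)\to W$, the preimage being taken in $Y^{\rm an}$.

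A line bundle $\mathcal L$ *tropicalizes to* $L$ if it has trivializations over such a cover whose transition functions $g$ have $\log|g|$ equal to the pullbacks of the transition functions of $L$.

Assume the hypotheses of Theorem D. Choose the triangulation in §2 so that each closed star lies in some $W$. We omit $\rho$ when pulling functions back to $X^{\rm an}$.

A point of $S$, or a pure monomial, is *rational* if its coordinates, or its constant term, lie in $\log|K^\times|$ in these charts. This group is dense, so we may take all monomials in Proposition 2.1 to be rational. For a rational monomial $a$, choose a nowhere vanishing section $z^a$ of $\mathcal L^k$ on $\rho^{-1}(U_a)$ with $\log|z^a|=a$.

A *Fubini–Study metric* is given by a weight $\varphi'=\frac1{k_0}\max_i\log|\sigma_i|$, where the $\sigma_i$ are sections of $\mathcal L^{k_0}$ without common zeros. We use two known facts.

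- Piecewise linear metrics are model metrics. Their semipositivity is a local property, and is preserved by taking minima [GM].
- A semipositive model metric on an ample line bundle is a uniform limit of Fubini–Study metrics [BE].

A rational pure system defines a metric that is locally a minimum of the trivial metrics $|s/z^a|$. Applying these facts to one such system and using (S1), we obtain a Fubini–Study weight with
$$|\varphi'-\varphi|<\gamma .$$

**Lemma 6.1.** *Fix a finite cover of $X^{\rm an}$ by strictly affinoid domains. There is a constant $C$ such that, for all large $k$, every Čech $1$-cocycle $c$ of $\mathcal L^k$ is the coboundary of a cochain of norm at most $C\|c\|$. The norms are supremum norms for $k\varphi'$.*

*Proof.* The $\sigma_i$ define a finite map $\pi:X\to\mathbb P^m$. Let $X_i$ be the preimages of the standard affinoids of $\mathbb P^m$.

On $X_i$, the section $\sigma_i$ trivializes $\mathcal L^{k_0}$ isometrically. So the normed Čech complex of the induced cover of $X_i$ depends only on $k$ modulo $k_0$. By Tate acyclicity and the open mapping theorem, $c|_{X_i}$ has a primitive with a bound independent of $k$. The differences of these primitives form a cocycle for the cover $(X_i)$. It therefore suffices to treat that cover.

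Push forward to $\mathbb P^m$. We show that, for a coherent sheaf $\mathcal F$ and $p\ge1$, the $p$-cocycles of $\mathcal F(l)$ on the standard cover have primitives with a bound independent of $l\gg0$. For $\mathcal O(l)$ with $l\ge0$, the usual computation monomial by monomial gives the constant $1$. In general choose an exact sequence
$$0\to\mathcal F'\to\mathcal O(-b)^{\oplus t}\to\mathcal F\to0 .$$
On the standard affinoids and their intersections, it is exact with bounds independent of the twist. Descending induction on $p$ proves the assertion. Apply it to $\pi_*\mathcal L^j$ for $0\le j<k_0$. ∎

**Lemma 6.2.** *For all large $k$ and every rational pure system $f$ of degree $k$, there is $s\in H^0(X,\mathcal L^k)$ such that, for every $x\in S$,*
$$\log\Big|s-\sum_{a\text{ active at }x}z^a\Big|<f(x)\qquad\text{on }\rho^{-1}(x). \tag{6.1}$$

*Proof.* Cover $S$ by finitely many sets $Q_\alpha$ of diameter less than $R$, each cut out in a chart by a small rational coordinate box. Their preimages are strictly affinoid. This cover does not depend on $k$ or $f$.

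Let $s_\alpha$ be the sum of the $z^a$ over those $a$ that are active somewhere within distance $R$ of $Q_\alpha$. By (S2), it is defined on $\rho^{-1}(Q_\alpha)$. Also by (S2), on overlaps we have
$$\log|s_\alpha-s_\beta|<k(\varphi-4\gamma)<k(\varphi'-3\gamma).$$
Lemma 6.1 gives sections $t_\alpha$ with $s_\alpha-s_\beta=t_\alpha-t_\beta$ and
$$\log|t_\alpha|<\log C+k(\varphi-2\gamma).$$
For large $k$ this is less than $k(\varphi-\gamma)<f$. The sections $s_\alpha-t_\alpha$ glue to a section satisfying (6.1), which is algebraic by GAGA. ∎

**Proof of Theorem D.** Lift the family of Proposition 2.1 to sections $s_0,\dots,s_N$. By its construction $N\ge2n+1$, and we may assume that $\mathcal L^k$ is very ample. A general $(N+1)$-tuple of sections therefore embeds $X$. Condition (6.1) persists when we add a small section, and small balls are Zariski dense. So we may assume that $(s_0:\dots:s_N)$ is a closed embedding.

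By (6.1), $\log|s_j|\le f_j$, with equality wherever only one monomial is active. So $\operatorname{Trop}(X)\subset\widehat S\subset\mathbb{TP}^N$.

The set $\widehat S\cap\mathbb R^N$ retracts onto $S$, so it is a connected tropical manifold. Every balanced weighting of the top-dimensional cells of a Bergman fan is constant [FR]. The set $\operatorname{Trop}(X)\cap\mathbb R^N$ is nonempty, balanced and of pure dimension $n$. It therefore equals $\widehat S\cap\mathbb R^N$, with constant multiplicity. Taking closures gives $\operatorname{Trop}(X)=\widehat S$.

It remains to compute the multiplicity at one point. Take a rational $x\notin Z_{n-1}$ at which every $f_j$ has one active monomial. Put $w=(f_0(x):\dots:f_N(x))$. The fibre of the tropicalization over $w$ is $\rho^{-1}(x)$. This is an affinoid torus $\{|z_1|=\dots=|z_n|=1\}$, where the $z_i$ are rescaled monomials in the chart coordinates.

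By separation, there are Laurent monomials $u_i$ in the $s_j/s_0$, rescaled by constants, with $|u_i|=|z_i|$ over a neighbourhood of $x$. So $u_i/z_i$ has constant reduction on $\rho^{-1}(x)$. Hence $(u_1,\dots,u_n)$ maps this fibre isomorphically onto the affinoid torus. The initial degeneration at $w$ is therefore $\mathbb G_m^n$ (see [BPR, §4]), and the multiplicity is $1$. ∎

## 7. Applications

### Proof of Theorem A

**(1)⇒(2).** Write $X^{\rm an}=T^{\rm an}/\Lambda$, with $T$ a torus. Tropicalization induces a matroidal fibration over $\mathbb R^n/\operatorname{trop}(\Lambda)$, with $Y=T$.

Sections of an ample $\mathcal L$ are functions satisfying $s(\lambda z)=c_\lambda\chi_\lambda(z)s(z)$. Here the $\chi_\lambda$ are characters, and the form $\log|\chi_\lambda(\lambda')|$ is symmetric and positive definite [BoL]. So $\mathcal L$ tropicalizes to a line bundle with a quadratic section whose Hessian is positive definite. Theorem D applies.

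**(2)⇒(3).** Intersect $X$ with the coordinate torus.

**(3)⇒(1).** Let $G^{\rm an}\to X^{\rm an}$ be the Raynaud uniformization [BoL]. It is a topological covering, and $G$ is an extension of an abelian variety $B$ with good reduction by a torus. We must show that $B=0$.

Let $\tilde\xi$ be the Shilov point of the maximal formal subgroup of $G^{\rm an}$. It maps to the point of $B^{\rm an}$ that reduces to the generic point. Its image $\xi\in X^{\rm an}$ lies over the generic point of $X$, and has value group $|K^\times|$.

Let $U$ be the open set in (3) and $w=\operatorname{trop}(\xi)$. Let $\mathcal Y\subset U^{\rm an}$ be the fibre over $w$. It is the generic fibre of a formal scheme with special fibre $\operatorname{in}_w(U)$ [BPR, §4]. By [Car, Theorem 8], that special fibre is a reduced complement of a hyperplane arrangement. Smooth affine formal lifts are unique, so
$$\mathcal Y\cong\{z\in\mathbb P^{n,\rm an}:|\ell_0(z)|=\dots=|\ell_m(z)|\}$$
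for linear forms $\ell_i$ lifting the arrangement.

The space $\mathcal Y$ is contractible, being the generic fibre of a connected smooth formal scheme [Ber]. So its inclusion in $X^{\rm an}$ lifts to $G^{\rm an}$, with $\xi\mapsto\tilde\xi$. This gives a map $\mathcal Y\to B^{\rm an}$.

Any two $K$-points of $\mathcal Y$ lie on the intersection of $\mathcal Y$ with a line. That intersection is $\mathbb P^1$ minus finitely many residue discs. Its map to $B$ extends to a semistable formal model, whose special fibre is connected with rational components. So the map has constant reduction.

Thus all $K$-points of $\mathcal Y$ map to one residue class of $B$. The preimage of the complement of this class is a compact strictly analytic domain without $K$-points, so it is empty. Since $\xi$ maps to a point with generic reduction, $B=0$. ∎

### Proof of Corollary E

We may assume $n\ge2$. In the embedding just constructed, put $C=\{s_1=\dots=s_{n-1}=0\}$. For rational $x$, the fibre $\rho^{-1}(x)$ is an affinoid torus. By (6.1) and unimodularity, the normalized sections $s_j$ reduce on it to polynomials $1+y_{j1}+\dots+y_{je_j}$ in disjoint sets of torus coordinates.

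So $C^{\rm an}\cap\rho^{-1}(x)$ is empty, or is the generic fibre of a smooth formal curve with rational special fibre. All points of type 1 or 2 lie over rational points of $S$. Hence $C$ is smooth, and all its points of type 2 have genus zero.

As a complete intersection of ample divisors, $C$ is connected and meets every nonzero effective divisor. It therefore lies in no translate of a proper abelian subvariety. So $C$ is a Mumford curve, and $\operatorname{Jac}(C)\to X$ is surjective. ∎

### Proof of Theorem B

The quotient $X=\Omega^n_K/\Gamma$ is smooth and projective, with ample canonical bundle [Mus]. Let $\varpi$ be a uniformizer of $F$, and let $\mathbb F_q$ be the residue field.

**The fibration.** The Bruhat–Tits building $\mathfrak B$ is the space of norms, up to scaling, on the $F$-linear forms in $n+1$ variables. Define $\rho:\Omega^n\to\mathfrak B$ by $\|\ell\|=|\ell(z)|$.

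Let $v$ be a vertex, represented by a lattice $\Lambda_v$. Choose a set $E_v\subset\Lambda_v$ of representatives for the lines in $\Lambda_v/\varpi\Lambda_v$. Since $\Gamma$ acts freely, these choices can be made equivariantly. The preimage of the open star of $v$ is defined by
$$|\varpi|<|\ell(z)/\ell'(z)|\qquad(\ell,\ell'\in E_v).$$
On this set, every primitive form in $\Lambda_v$ has the same absolute value as its representative in $E_v$. The coordinates $(\log\|\ell\|)_{\ell\in E_v}$ identify the star with an open piece of the Bergman fan of $\mathbb P^n(\mathbb F_q)$. They identify $\rho$ with the tropicalization of the complement of the hyperplanes in $E_v$.

The action of $\Gamma$ on $\mathfrak B$ is free, proper and cocompact. So $X^{\rm an}\to\mathfrak B/\Gamma$ is a matroidal fibration.

**The line bundle.** For each basis $\ell_0,\dots,\ell_n$, the form $\bigwedge_{i\ge1}d\log(\ell_i/\ell_0)$ trivializes the canonical bundle of $\Omega^n$. The ratio of two such forms is a Laurent monomial in linear forms. So the canonical bundle tropicalizes to a line bundle $L$. This form defines the affine section
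$$\varphi_0+\log\|\ell_0\wedge\dots\wedge\ell_n\|-\sum_i\log\|\ell_i\|,$$
where $\varphi_0$ is a continuous invariant section independent of the basis.

**Positivity.** Let $\mu_v$ be the average of these sections over all bases of $\Lambda_v$ contained in $E_v$. Given a norm, choose an orthogonal basis for it that is also a basis of $\Lambda_v$. Let its log-norms be $\lambda_0\ge\dots\ge\lambda_n$.

If the first nonzero coordinate of $\ell\in E_v$ modulo $\varpi$ is the $i$-th, then $\log\|\ell\|\ge\lambda_i$. This happens for a proportion $p_i=q^{n-i}/(1+q+\dots+q^n)$ of $E_v$. Every element of $E_v$ occurs equally often in the average, and the $p_i$ decrease strictly. Summation by parts gives
$$\mu_v-\varphi_0\le\sum_i\big(1-(n+1)p_i\big)\lambda_i\le-2c(\lambda_0-\lambda_n)$$
for a constant $c>0$ depending only on $n$ and $q$.

Consider the real affine sections
$$a=\mu_v+c\log\big(\|\ell\|/\|\ell'\|\big),\qquad v\text{ a vertex},\quad \ell,\ell'\in E_v .$$
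They satisfy $a-\varphi_0\le-c(\lambda_0-\lambda_n)$, which tends to $-\infty$ with the distance from $v$. So the sum
$$\Phi(x,t)=\sum_a\max\big(a(x)-t,\,0\big)^2$$
is locally finite. For a constant $T>0$, the equation $\Phi(x,\varphi(x))=T$ defines a $\Gamma$-invariant section $\varphi$.

By cocompactness, for large $T$ all the sections $a$ belonging to $v$ exceed $\varphi$ on the star of $v$. Their differences span the chart coordinates. Hence, near each point $(x,\varphi(x))$, the function $\Phi$ extends to a function on $V\times\mathbb R$ that is strictly convex and strictly decreasing in $t$. Its level set is the graph of a strictly convex function extending $\varphi$. So $L$ is positive, and Theorem D applies. ∎
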